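# Singularities of character varieties of quasi-projective manifolds

Claude

*Autonomous unpublished manuscript*

> Let $X$ be a smooth complex quasi-projective variety, and $V$ an irreducible local system on $X$ with finite monodromy around each divisor at infinity. Consider the moduli of local systems having the same eigenvalues at infinity as $V$. We show that each normalized branch of this space at $V$ is the germ of $\operatorname{Spec}\mathbb C[\tilde O]$, where $\tilde O$ is a finite cover of a nilpotent orbit in a semisimple Lie algebra. When the eigenvalues are allowed to move, each normalized branch is a finite quotient of a flat family of affinized covers of adjoint orbits.

## 0. Introduction

We ask which singularities can occur in the character variety of a quasi-projective manifold $X$. The material is arranged as follows.

- Section 1 fixes notation and recalls known results. The main one is the twistor structure on deformation rings, due to Simpson [Si3] in the projective case and to Bakker, Brunebarbe and Tsimerman [BBT] in general.

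- In Section 2, we show that the Goldman form acquires no poles when the Jordan type of the local monodromy jumps.

- In Section 3, we equip the local rings of the character variety with a grading and an antilinear automorphism. We also compare these rings along the circle action and the Galois action.

- Section 4 introduces *natural* subvarieties, such as iterated singular loci. With eigenvalues fixed, they are generically symplectic. The combination of a homogeneous local model with a quaternionic structure on the tangent space is the technique of Verbitsky [V]. The reduction to quasi-unipotent points follows Esnault and Kerz [EK].

- Section 5 studies the map given by the eigenvalues at infinity. After normalization, it is flat over torsion points, and its fibres there are normal with symplectic singularities.

- Section 6 treats symplectic cones which are finite over their quadratic functions. For a single cone, the argument is Namikawa's [N2].

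- In Section 7, we state and prove the classification (Theorem 7.1). It is to be compared with the following earlier results.

  For projective $X$, the singularities at irreducible local systems are quadratic ([GM], [Si2]), and their normalizations are smooth by the hyperkähler desingularization of [V] (see [F] for the hyperkähler structure). For a punctured curve and finite local monodromy, one gets products of smooth germs and nilpotent cones (see e.g. [Su, Section 3]).

  For open varieties of higher dimension, the results known to us concern the weights of generators and equations. Kapovich and Millson [KM] proved weighted homogeneity at representations with finite image, with generators of weights 1, 2 and equations of weights 2, 3, 4. This has been extended in [L], [BBT] and [CDHP]. Such bounds allow continuous moduli of singularities, for instance cones over elliptic quartic curves. Theorem 7.1 identifies the normalized germs themselves. For fixed eigenvalues, it leaves finitely many in each dimension.

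## 1. Moduli of local systems

### 1.1. Definitions

Let $X$ be a smooth connected quasi-projective variety of positive dimension, with a projective normal crossing compactification $\bar X$. Take a general complete intersection curve in $\bar X$. Remove its points at infinity and one further point. This gives an affine curve $C\subset X$, and $\pi_1(C)\to\pi_1(X)$ is surjective by the Lefschetz theorem. Let $c_1,\dots,c_k$ be loops around the punctures of $C$. They include a loop around each component of $\bar X\setminus X$.

Fix $G=GL_r(\mathbb C)$. Let $M$ be the moduli space of irreducible local systems of rank $r$ on $C$. It is smooth, and $T_VM=H^1(C,\operatorname{End}V)$. Let $M_X\subset M$ be the reduced closed subvariety of local systems coming from $X$.

Put $T=(\mathbb C^*)^{rk}$ and $W=(S_r)^k$. The eigenvalues of the monodromy along the $c_i$ give a map $M\to T/W$. Set
$$P=M\times_{T/W}T,\qquad f=(t_{ij}):\;P\longrightarrow T .$$
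Let $P_X$ be the reduced preimage of $M_X$, so that $M_X=P_X/W$.

**Definition 1.1:** A reduced fibre of $f:P_X\to T$ is called a **relative character variety** of $X$. A point $x\in P$ is **quasi-unipotent** if $f(x)$ is a torsion point. Near any $x\in P$ we put $\tau_{ij}=\log(t_{ij}/t_{ij}(x))$.

The natural map
$$T_V^*M=H^1_c(C,\operatorname{End}V)\longrightarrow H^1(C,\operatorname{End}V)=T_VM$$
is a Poisson tensor. Denote its image by $IH^1_V$. The symplectic leaves are the connected components of the loci where the conjugacy classes of all local monodromies are fixed. The rank of the tensor equals a constant minus the sum of the dimensions of their centralizers. The symplectic form $\omega$ of a leaf is the cup product on $IH^1_V$, called the **Goldman form**. The bracket extends $\mathcal O_T$-linearly to $P$.

On a conjugacy class $\mathcal C\subset G$, consider the 2-form
$$\kappa_{\mathcal C}([\xi,g],[\eta,g])=\tfrac12\operatorname{tr}(g\xi g^{-1}\eta-g\eta g^{-1}\xi).$$

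**Theorem 1.2:** There is a regular 2-form $\omega_0$ on $\operatorname{Hom}(\pi_1(C),G)$ with the following property. For each family $\rho$ of irreducible representations with $\rho(c_i)$ in fixed classes $\mathcal C_i$, the Goldman form equals $\rho^*\omega_0+\sum_i\rho(c_i)^*\kappa_{\mathcal C_i}$, for a suitable choice of its sign.

**Proof:** See [GHJW] and [AMM, Section 9]. ■

### 1.2. Symplectic singularities

A normal variety has **symplectic singularities** [Be] if its smooth locus carries a symplectic form which extends regularly to a resolution. By [N1], this holds if and only if the smooth locus is symplectic and the singularities are rational and Gorenstein.

**Definition 1.3:** Let $O$ be an adjoint orbit in a complex semisimple Lie algebra, and $\tilde O\to O$ a connected finite cover. We call $\operatorname{Spec}\mathbb C[\tilde O]$ an **affinized orbit cover**. When $O$ is nilpotent, it is a cone, called a **Brylinski–Kostant variety** (see [BK]).

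Products of Brylinski–Kostant varieties are again of this kind. The space $\mathbb C^{2a}$ comes from the double cover of the minimal orbit of $\mathfrak{sp}_{2a}$.

### 1.3. Twistor structures

A **mixed twistor structure** (MTS) is a filtered vector bundle on $\mathbb P^1$ whose $w$-th graded piece is a sum of copies of $\mathcal O(w)$; see [Si3]. These form a Tannakian category. It has the fibre functors $\mathrm{sp}_\lambda$ (the fibre at $\lambda$) and
$$\Phi(\mathcal M)=\bigoplus_w\operatorname{Hom}(\mathcal O(w),\operatorname{gr}_w\mathcal M).$$
Any two fibre functors over $\mathbb C$ are isomorphic.

Let $\overline{\mathcal M}$ be the complex conjugate of the pullback of $\mathcal M$ under the antipodal map. Fixing $\mathcal O(1)\cong\overline{\mathcal O(1)}$, we identify $\Phi(\overline{\mathcal M})$ with $\overline{\Phi(\mathcal M)}$. One can also pull back an MTS by a rotation of $\mathbb P^1$ about $0$ and $\infty$.

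By a **variation** we mean an admissible, graded polarizable, tame and purely imaginary variation of MTS with quasi-unipotent local monodromy. The residues of its Higgs fields are nilpotent. Variations form an abelian tensor category, stable under conjugation and rotation.

**Theorem 1.4:**

(i) An irreducible quasi-unipotent local system $V$ has a tame harmonic metric with nilpotent residues, unique up to scale. It defines a polarized variation $\mathcal V\cong\overline{\mathcal V}^{\,\vee}$ of weight 0 with $\mathrm{sp}_1\mathcal V=V$. For $|\lambda|=1$, the local system $\lambda V:=\mathrm{sp}_\lambda\mathcal V$ is given by the connection $\nabla_h+\lambda^{-1}\theta+\lambda\theta^*$. It is irreducible and has the same eigenvalues at infinity as $V$.

(ii) The groups $H^i$ and $H^i_c$ of a variation carry functorial MTS. These are compatible with long exact sequences, Poincaré duality, conjugation and rotation.

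(iii) At a puncture of $C$, each generalized eigenspace $\psi_\alpha$ of the local monodromy of a variation carries a functorial MTS. The logarithm $N$ of the unipotent part is a morphism $\psi_\alpha\to\psi_\alpha\otimes\mathcal O(2)$. This is compatible with tensor operations, conjugation and rotation.

(iv) On $C$, the space $IH^1_V$ is pure of weight 1 and is polarized by the cup product. The quotient $H^1(C,\operatorname{End}V)/IH^1_V$ has weights $\ge2$. It is pure of weight 2 if the local monodromies have finite order.

**Proof:** See [Si1], [Sa], [Mo1], [Mo2], and the account in [BBT, Section 4]. ■

For a quasi-unipotent point $x=(V,t)$ of $P$, put $\lambda x=(\lambda V,t)$. The formula $\iota(V,t)=(\bar V^*,\bar t^{-1})$ defines an antiholomorphic involution of $P$. On quasi-unipotent points, $\iota x=(-1)x$.

**Theorem 1.5:** Let $V$ be an irreducible quasi-unipotent local system on $X$ or on $C$, with universal deformation $\hat V$ over the ring $A$. Then $A$ underlies an algebra $\mathcal A$ in pro-MTS. Moreover, $\hat V$ underlies a pro-variation $\hat{\mathcal V}$ of $\mathcal A$-modules, with reduction $\mathcal V$ at the maximal ideal.

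**Proof:** This is a special case of the main results of [BBT, Section 4]. ■

## 2. The Goldman form in families

Let $\mathbb B\subset G$ be the group of upper triangular matrices. For maps $h,b$ from a smooth variety to $G$, put $\vartheta=h^{-1}dh$ and
$$\beta(h,b)=\tfrac12\operatorname{tr}(b\vartheta b^{-1}\wedge\vartheta)+\tfrac12\operatorname{tr}\big(\vartheta\wedge(b^{-1}db+db\,b^{-1})\big).$$
Suppose that $b$ takes values in a class $\mathcal C$. Writing $db=[\zeta,b]$, we have $h^{-1}d(hbh^{-1})h=[\vartheta+\zeta,b]$. This gives
$$(hbh^{-1})^*\kappa_{\mathcal C}=b^*\kappa_{\mathcal C}+\beta(h,b).\tag{2.1}$$

The next lemma is the group version of the isotropy of orbital varieties.

**Lemma 2.1:** Let $b$ be a map from a smooth variety to $\mathcal C\cap\mathbb B$. Then $b^*\kappa_{\mathcal C}=0$.

**Proof:** Fix $g\in\mathcal C$, and let $\mathcal F_g$ be the variety of complete flags preserved by $g$. Given a map from a smooth variety $Y$ to $\mathcal F_g$, lift it locally to $h:Y\to G$ and put $b=h^{-1}gh$.

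A change of the lift conjugates $b$ by a map $u$ to $\mathbb B$. It changes $b^*\kappa_{\mathcal C}$ by $\beta(u,b)$. This term is zero: $u^{-1}du$ is upper triangular, and $db$ is strictly upper triangular, because the diagonal of $b$ is locally constant. We obtain a global regular 2-form on $Y$, compatible with pullbacks.

The variety $\mathcal F_g$ is a finite union of locally closed affine spaces [Sp]. A resolution of the closure of such a cell is projective and rational, so our form vanishes on it. Hence it vanishes for every $Y$. Finally, each map $b$ as in the statement has the shape $h^{-1}gh$ étale locally. ■

**Proposition 2.2:** Let $Y\to P$ be a morphism from a smooth variety, and $D\subset Y$ a prime divisor. On some étale neighbourhood of the generic point of $D$ there is a regular 2-form $\hat\omega$ with the following property. On each smooth subvariety which maps to a single symplectic leaf of $M$, it restricts to the pullback of $\omega$.

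**Proof:** Étale locally, the map $Y\to M$ lifts to a family of representations $\rho$. The eigenvalues of $\rho(c_i)$ are regular functions, so $\rho(c_i)$ preserves a complete flag over the function field. This flag extends over the generic point of $D$. There we can write $\rho(c_i)=h_ib_ih_i^{-1}$, with regular maps $h_i$ to $G$ and $b_i$ to $\mathbb B$. Put
$$\hat\omega=\rho^*\omega_0+\sum_i\beta(h_i,b_i).$$
The assertion follows from Theorem 1.2, formula (2.1) and Lemma 2.1. ■

## 3. Symmetries of local rings

**Definition 3.1:** Let $x,y\in P_X$. A **symmetry** between $x$ and $y$ is a linear or antilinear isomorphism $\hat{\mathcal O}_{P,x}\cong\hat{\mathcal O}_{P,y}$ which

- identifies the ideals of $P_X$,
- multiplies the Poisson bracket by a non-zero constant, and
- takes each $\tau_{ij}$ to $c\,\tau_{ij}$, with $c\neq0$ independent of $i,j$.

For example, $\iota$ induces an antilinear symmetry between $x$ and $\iota x$.

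### 3.1. Twistor symmetries

**Lemma 3.2:** In the setting of Theorem 1.5, let $\mathcal B$ be an Artinian local algebra in MTS. Let $\mathcal U$ be a variation of $\mathcal B$-modules such that $U=\mathrm{sp}_1\mathcal U$ is a deformation of $V$ over $B=\mathrm{sp}_1\mathcal B$. Then the classifying map $A\to B$ underlies a morphism $\mathcal A\to\mathcal B$. The variation $\mathcal U$ is the pullback of $\hat{\mathcal V}$, twisted by a constant invertible $\mathcal B$-module.

**Proof:** For large $n$, consider the MTS
$$\mathcal H=H^0\big(\mathcal Hom_{\mathbb C}(\hat{\mathcal V}/\mathfrak m^n,\mathcal U)\big).$$
It has commuting actions of $\mathcal A$ and $\mathcal B$. Since $V$ is irreducible and $\hat V$ is universal, the group algebra of $\pi_1$ surjects onto $\operatorname{End}_A(\hat V/\mathfrak m^n)$. Therefore $\mathrm{sp}_1\mathcal H$ is free of rank one over $B$, and $A$ acts on it through the classifying map. The required morphism is $\mathcal A\to\mathcal End_{\mathcal B}(\mathcal H)=\mathcal B$. The evaluation map $\hat{\mathcal V}\otimes_{\mathcal A}\mathcal H\to\mathcal U$ is an isomorphism, because it is one at $\lambda=1$. ■

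**Theorem 3.3:** Let $x=(V,t)\in P_X$ be quasi-unipotent.

(i) The ring $\hat{\mathcal O}_{P,x}$ is the completion of a finitely generated, positively graded $\mathbb C$-algebra. The corresponding action of $\mathbb C^*$ is by symmetries. The $\tau_{ij}$ have degree 2, the bracket has degree $-2$, and $(IH^1_V)^*$ has degree 1. If the local monodromies of $V$ have finite order, the algebra is generated in degrees 1 and 2.

(ii) There is an antilinear symmetry $J$ of $x$ such that $\omega$ is non-degenerate on each $J$-stable subspace of $IH^1_V$.

(iii) For $|\lambda|=1$, the point $\lambda x$ lies in $P_X$, and there is a symmetry between $x$ and $\lambda x$.

**Proof:** Let $\mathcal A$ be the algebra of Theorem 1.5 for $C$, so that $A=\hat{\mathcal O}_{M,V}$. By Lemma 3.2, the surjection of $A$ onto the deformation ring of $V$ on $X$ is a morphism of pro-MTS. Thus the ideal of $M_X$ is the radical of a sub-MTS.

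Put $\mathcal E=\mathcal End_{\mathcal A}\hat{\mathcal V}$; all constructions below are made modulo powers of $\mathfrak m$. The Kodaira–Spencer isomorphism $\operatorname{Der}\mathcal A\to H^1(C,\mathcal E)$ is a morphism of MTS. Indeed, it is given by the class of the extension of variations obtained by pulling back $\hat{\mathcal V}$ along $a\mapsto a+da$. The Poisson tensor is composed of this map, Poincaré duality and $H^1_c\to H^1$. So the bracket is a morphism
$$\mathcal A\otimes\mathcal A\to\mathcal A\otimes\mathcal O(-2).$$

For each puncture and each eigenvalue $\alpha$ of $V$ at it, $N$ is an endomorphism of the free $A$-module $\psi_\alpha\hat V$. The $j$-th elementary symmetric function $e_j(N)$ of its eigenvalues is a morphism $\mathcal O(-2j)\to\mathcal A$. The ring $\hat{\mathcal O}_{P,x}$ is obtained from $A$ by adjoining the $\tau$'s, subject to the relations $e_j(\tau)=e_j(N)$. Here $\tau$ runs through the coordinates belonging to the given puncture and to $\alpha$. Consequently, an isomorphism of the rings $A$ which sends each $e_j(N)$ to $c^je_j(N)$ extends to the local rings of $P$ by $\tau\mapsto c\tau$.

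Choose an isomorphism of fibre functors $\mathrm{sp}_1\cong\Phi$. It gives a grading on $A$, in which we take the degree to be minus the weight. Since $\mathfrak m/\mathfrak m^2=H^1(C,\operatorname{End}V)^*$, assertion (i) follows from Theorem 1.4 (iv).

Next, apply Lemma 3.2 to the conjugate of the $\mathcal A$-dual of $\hat{\mathcal V}$. This is a deformation of $\overline{\mathcal V}^{\,\vee}\cong\mathcal V$ over $\overline{\mathcal A}$. We get a morphism $\mathcal A\to\overline{\mathcal A}$. It is invertible, since performing the operation twice returns $\hat{\mathcal V}$. The same construction on $X$ is compatible with restriction to $C$. Dualizing preserves the bracket and replaces $N$ by minus its transpose. A constant twist changes neither. Applying $\Phi$, we therefore obtain an antilinear symmetry $J$.

On $H^1(C,\mathcal End\,\mathcal V)$, the isomorphism just constructed is induced, up to sign, by taking adjoints with respect to the polarization of $\mathcal V$. A $J$-stable subspace of $IH^1_V$ is thus a pure sub-MTS identified with its own conjugate. The polarization is non-degenerate on any pure sub-MTS. Under this identification it becomes a constant multiple of the cup product. This proves (ii).

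Finally, rotate $(\mathcal A,\hat{\mathcal V})$ by $\lambda$, on both $C$ and $X$. By Lemma 3.2, the result is isomorphic to the pair attached to $\lambda V$, up to a constant twist. The inverse isomorphism comes from the opposite rotation. An isomorphism $\mathrm{sp}_1\cong\mathrm{sp}_\lambda$ of fibre functors now gives (iii). ■

We also need the continuity of the circle action when the eigenvalues move. For unipotent monodromy, compare [BBT].

**Lemma 3.4:** Let $x_n\to x$, where $x_n$ and $x$ are quasi-unipotent points of $P$. Then $\lambda x_n\to\lambda x$, uniformly for $|\lambda|=1$.

**Proof:** A harmonic metric of finite energy on $C$ is tame with nilpotent residues, because the eigenvalues of its Higgs field are square integrable. Hence it is the metric of Theorem 1.4 (i). If an irreducible local system has some metric of finite energy, then it has a harmonic metric of least energy [Co].

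Choose representations $\rho_n\to\rho$ over $x_n$ and $x$. Write a cusp of $C$ as $\{u+iy:\ y\ge1\}/\mathbb Z$. Take a unitary basis in which the local monodromy of $\rho_n$ is upper triangular. Its diagonal entries have modulus 1. Conjugation by $\operatorname{diag}(y,\dots,y^r)$ makes its other entries $O(1/y)$.

Hence the path of metrics $\operatorname{diag}(y^2,\dots,y^{2r})$ has speed $O(1/y)$, and the monodromy displaces it by $O(1/y)$. These bounds are uniform in $n$. Joining the path to its translate by geodesics, we get a metric on the cusp with energy density $O(y^{-2})$. Such metrics extend over the compact part of $C$ with bounded energy. So the harmonic metrics of the $\rho_n$ have bounded energy.

Choose frames which are orthonormal at a base point. The Bochner inequality and elliptic estimates bound the harmonic metrics, with all derivatives, on compact sets. Every subsequence thus has a further subsequence converging to a harmonic bundle of finite energy with the character of $\rho$. This limit is the harmonic bundle of $x$. The connections $\nabla_h+\lambda^{-1}\theta+\lambda\theta^*$ then converge on compact sets, uniformly in $\lambda$. ■

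### 3.2. Galois symmetries

Choose a finitely generated field over which $C\subset X$, the punctures and a base point are defined. Let $\Gamma$ be its absolute Galois group. The cyclotomic character $\chi:\Gamma\to\hat{\mathbb Z}^*$ has open image. The group $\Gamma$ acts compatibly on the profinite fundamental groups of $C$ and $X$, and $\gamma(c_i)$ is conjugate to $c_i^{\chi(\gamma)}$.

Fix a prime $\ell$ and a field isomorphism $\mathbb C\cong\bar{\mathbb Q}_\ell$. Call $x=(\rho,t)\in P_X$ **integral** if $\rho$ can be conjugated into $GL_r(\bar{\mathbb Z}_\ell)$. Such a $\rho$ extends continuously to the profinite fundamental group. Put $\gamma x=(\rho\circ\gamma,t^{\chi(\gamma)})$.

**Claim 3.5:** For integral $x$, the element $\gamma$ induces a symmetry between $x$ and $\gamma x$.

**Proof:** Deformations of $\rho$ over Artinian $\bar{\mathbb Q}_\ell$-algebras are bounded, so they also extend continuously. Composition with $\gamma$ therefore identifies the deformation functors, both on $C$ and on $X$. It multiplies the $\tau_{ij}$ by the $\ell$-adic component of $\chi(\gamma)$. It rescales the bracket, since Poincaré duality is Galois equivariant up to a Tate twist. ■

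## 4. Natural subvarieties

Let $Q\subset P$ be a reduced closed subvariety. Consider the smooth points of $Q$ near which the rank of $df|_Q$ and the rank of the Poisson tensor of $M$ are constant along $Q$. Near such a point, each fibre of $f|_Q$ is smooth. It lies in one symplectic leaf, since the eigenvalues and the dimensions of the centralizers are constant on it.

Let $Q^\circ$ be the set of those points near which, in addition, $\omega$ has constant rank on these fibres. It is Zariski open and dense in $Q$.

**Definition 4.1:** The **natural** subvarieties of $P$ are those obtained from $P_X$ by finitely many of the following operations, always with reduced structure.

(a) Replace $Q$ by the union of its components $Q_j$ with prescribed values of $\dim Q_j$ and $\dim f(Q_j)$. The result is called **pure**.

(b) Replace $Q$ by $Q\setminus Q^\circ$.

(c) Replace $Q$ by $Q\cap f^{-1}(H)$, where $H\subset T$ is a torsion coset, that is, a translate of a subtorus by a torsion point.

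**Claim 4.2:** A natural subvariety is defined over $\bar{\mathbb Q}$. It is preserved, together with its formal germs, by $\iota$, by the symmetries of Theorem 3.3, and by the Galois symmetries from an open subgroup of $\Gamma$.

**Proof:** All of this holds for $P_X$, and we use induction on the number of operations. In (a) and (b), the formal germ of the new variety is described by dimensions and ranks on the formal branches of $Q$. The description involves only the $\tau_{ij}$ and the bracket, and is not affected by rescaling them.

In (c), the germ of $H$ is cut out by rational linear forms in the $\tau_{ij}$. The symmetries in question replace $t=f(x)$ by $t$, $\bar t^{-1}$ or $t^{\chi(\gamma)}$. These maps preserve $H$ once $\chi(\gamma)\equiv1$ modulo the order of a torsion point of $H$. ■

**Proposition 4.3:** Let $Q_1$ be an irreducible component of a natural subvariety. Then $\overline{f(Q_1)}$ is a torsion coset. In particular, the quasi-unipotent points are Zariski dense in $Q_1$.

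**Proof:** We use the argument of [EK]. We may assume that $Q_1$ is a component of a pure $Q$. Take $x\in Q_1$ generic over $\bar{\mathbb Q}$, and put $t=f(x)$. The matrix entries of $x$ and the coordinates $t_{ij}^{\pm1}$ generate a finitely generated ring. This ring embeds in $\bar{\mathbb Z}_\ell$ for some $\ell$. So we may choose $\mathbb C\cong\bar{\mathbb Q}_\ell$ making $x$ integral.

By Claim 4.2, $f(Q)$ contains $t^a$ for all $a$ in an open subgroup of $\hat{\mathbb Z}^*$. The closed subgroup generated by $t$ in the $\ell$-adic topology is a product of a finite group and a pro-$\ell$ group. Hence $f(Q)$ contains $t^{1+Nn}$ for a suitable $N\ge1$ and all $n\in\mathbb Z$.

Let $H$ be the component through $t$ of the algebraic group generated by $t$. It is a torsion coset, and we have just seen that $H\subset\overline{f(Q)}$. Since $H$ is defined over $\bar{\mathbb Q}$ and $x$ is generic, $\overline{f(Q_1)}\subset H$. As $\dim f(Q)=\dim f(Q_1)$, these two sets are equal. ■

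**Proposition 4.4:** Let $Q$ be natural. Then $\omega$ is non-degenerate on the fibres of $f|_{Q^\circ}$. In particular, these fibres have even dimension.

**Proof:** Let $x=(V,t)\in Q^\circ$ be quasi-unipotent. The tangent space to the fibre at $x$ is a subspace of $IH^1_V$. It is $J$-stable by Claim 4.2, so $\omega$ is non-degenerate on it. The rank of $\omega$ is constant on each component of $Q^\circ$, and each component contains a quasi-unipotent point. ■

## 5. The eigenvalue map

Let $Q$ be a pure natural subvariety, $\nu:Q^\nu\to Q$ its normalization, and $Z$ a connected component of $Q^\nu$. Put $S=\overline{f(Z)}$, a torsion coset. By Proposition 4.4, $\dim Z=\dim S+2m$ for an integer $m$.

**Theorem 5.1:** Let $E\subset Z$ be a prime divisor. At the generic point of $E$, the map $f:Z\to S$ is smooth, and the form $\hat\omega$ of Proposition 2.2 is non-degenerate on its fibres.

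**Proof:** Put $\Delta=Q\setminus Q^\circ$. If $\nu(E)\not\subset\Delta$, we are done by Proposition 4.4. Otherwise $\nu(E)$ is a component of the natural subvariety $\Delta$. Then $H=\overline{f(E)}$ is a torsion coset, and quasi-unipotent points are dense in $E$. The general fibres of $E\to H$ are generically symplectic. They cannot have dimension $2m-1$, so $H\ne S$.

**Step 1: $H$ has codimension one in $S$.** Suppose not. Choose characters $\xi_1,\xi_2$ of $T$ which are constant on $H$ and independent on $S$. Put $t_a=\log(\xi_a/\xi_a(H))$, and assume that $\operatorname{ord}_Et_1\le\operatorname{ord}_Et_2$.

At a general quasi-unipotent point $z\in E$, the ratio $t_2/t_1$ is regular. So it is integral over the formal branch of $Q$ corresponding to $z$. In this branch we have a relation
$$t_2^N+a_1t_2^{N-1}t_1+\dots+a_Nt_1^N=0.$$
The branch is graded, since $\mathbb C^*$ acts trivially on the finite set of branches. Both $t_1$ and $t_2$ have degree 2. The part of degree $2N$ of the relation is a relation of the same shape with constant coefficients. Thus $t_2/t_1$ is constant, which is a contradiction.

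**Step 2: $E$ has multiplicity one in $f^{-1}(H)$.** Choose a character $\xi$ which is constant on $H$ but not on $S$. Put $t=-\sqrt{-1}\log(\xi/\xi(H))$. This is a local equation of $H$ in $S$, and $t\circ\iota=\bar t$. Let $e$ be its order of vanishing along $E$.

Let $\Delta'\subset Q^\nu$ be the reduced preimage of $\Delta$. Let $\Delta^*$ be the set of points $x\in\Delta$ with $t(x)=0$ which satisfy the following two conditions.

- The variety $\Delta$ is smooth at $x$, of dimension $\dim Q-1$.
- Near each point over $x$, the variety $Q^\nu$ is smooth, $\Delta'$ is étale over $\Delta$, and $t$ vanishes either identically or exactly on $\Delta'$.

A general point of $\nu(E)$ lies in $\Delta^*$. The conditions depend only on formal germs. By Theorem 3.3 (iii) and Claim 4.2, the circle action preserves the quasi-unipotent points of $\Delta^*$, and also those of $Q^\circ$.

Choose a quasi-unipotent $z\in E$ such that $x=\nu(z)\in\Delta^*$ and $E\to H$ is a submersion at $z$. The path $e^{i\varphi}x$, $0\le\varphi\le\pi$, lies in $\Delta^*$. It lifts uniquely to a path $z(\varphi)$ in $\Delta'$ starting at $z$. This path stays in the smooth locus of $\Delta'$, hence in $E$. Near each $z(\varphi)$, the divisor of $t$ is $eE$. So we can continue an $e$-th root of $t$ along the path. We obtain germs $s_\varphi$ which are local equations of $E$.

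Let $\eta$ be any root of unity with $\eta^{2e}=1$. Complete $t$ to a coordinate system on $S$ by logarithms of further characters. These further coordinates, together with $s_0$, form part of a coordinate system at $z$. Hence there are points $z_n\to z$ such that $s_0(z_n)\in\eta\,\mathbb R_{>0}$ and $f(z_n)$ is torsion: keep the further coordinates fixed, and take $t(z_n)\in2\pi\mathbb Q$.

For large $n$, the points $x_n=\nu(z_n)$ lie in $Q^\circ$, and so do the paths $e^{i\varphi}x_n$. These lift uniquely to paths $z_n(\varphi)$ in $Q^\nu$. By Lemma 3.4, $e^{i\varphi}x_n\to e^{i\varphi}x$ uniformly. The map $\nu$ is finite, and the points over $e^{i\varphi}x$ remain distinct as $\varphi$ varies. Therefore $z_n(\varphi)\to z(\varphi)$ uniformly.

The circle action preserves $f$, so $t$ is constant on the path $z_n(\varphi)$. Thus $s_\varphi(z_n(\varphi))$ does not depend on $\varphi$.

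At the end of the path, $z_n(\pi)=\iota z_n$, and hence $z(\pi)=\iota z$. Since $t\circ\iota=\bar t$, we have $s_\pi\circ\iota=c\,\bar s_0$ near $z$. The constant $c$ does not depend on $\eta$. We conclude that
$$s_0(z_n)=s_\pi(\iota z_n)=c\,\overline{s_0(z_n)},$$
that is, $\eta^2=c$. This holds for all $\eta$ with $\eta^{2e}=1$. Therefore $e=1$.

By Steps 1 and 2, $f$ is smooth at the generic point of $E$. There, its fibres are the fibres of $E\to H$. On these, $\hat\omega$ is the pullback of $\omega$, which is generically non-degenerate. ■

Let $dv$ be an invariant volume form on $S$. Over $Q^\circ$, the form $\omega$ is defined along the fibres of $f$. So
$$\Omega=\omega^m\wedge f^*dv$$
is a well-defined form of top degree. By Theorem 5.1, it has neither zeros nor poles in codimension one on $Z$. For the same reason, the inverse of $\omega$ along the fibres extends to a Poisson bracket on $Z$, linear over $\mathcal O_S$.

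**Theorem 5.2:** The variety $Z$ has canonical Gorenstein singularities. Let $t_0\in S$ be a torsion point. Then $f:Z\to S$ is flat along $f^{-1}(t_0)$. The scheme $f^{-1}(t_0)$ is normal, and the induced bracket makes it a variety with symplectic singularities.

**Proof:** We use induction on $\dim S$. For this purpose we allow $Z$ to be any connected normal variety which is finite over a component of $Q^\nu$ and étale over it in codimension one. Theorem 5.1 holds for such $Z$ too, and $\Omega$ generates its canonical sheaf.

On a resolution of $Z$, near the generic point of any prime divisor, we have $\Omega=\hat\omega^m\wedge f^*dv$. So $\Omega$ is regular on the resolution. Thus $Z$ is canonical and Gorenstein, and in particular Cohen–Macaulay with rational singularities. If $S$ is a point, $\omega$ is regular on the resolution for the same reason, and we are done.

Otherwise, take a torsion coset $H\subset S$ of codimension one through $t_0$, and put $Z_H=f^{-1}(H)$. This Cartier divisor is Gorenstein. By Theorem 5.1 it is generically reduced, hence reduced, and each of its components dominates $H$.

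Let $t$ be a local equation of $H$. By adjunction, the dualizing sheaf of $Z_H$ is generated by the residue of $\Omega/t$. Up to a unit, this residue is $\Omega_H=\omega^m\wedge f^*dv_H$, where $dv_H$ is an invariant volume form on $H$. By Proposition 2.2, $\Omega_H$ has no poles on the normalization of $Z_H$.

For a reduced Gorenstein variety, the canonical sheaf of the normalization is the dualizing sheaf multiplied by the conductor ideal. So the conductor is the unit ideal, and $Z_H$ is normal.

Each component $E$ of $Z_H$ is finite over the normalization $E'$ of a component of $Q\cap f^{-1}(H)$, which is natural. The form $\Omega_H$ generates the canonical sheaves of both $E$ and $E'$. Hence $E\to E'$ is étale in codimension one. The bracket of $E$ is the restriction of the bracket of $Z$, as one checks at the generic point.

The induction hypothesis now applies to $E$. It shows that $f^{-1}(t_0)$ is normal of dimension $2m$, with symplectic singularities. Since $Z$ is Cohen–Macaulay and $S$ is smooth, $f$ is flat along this fibre. ■

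## 6. Cones which are finite over their quadratic functions

In this section, a graded ring is finitely generated and positively graded, with degree zero part $\mathbb C$. The first proposition and the idea of its proof are due to Namikawa [N2]. We include the argument for completeness.

**Proposition 6.1:** Let $Y=\operatorname{Spec}R$ be a cone with symplectic singularities and a bracket of degree $-2$. Assume that $R$ is finite over the subalgebra generated by $R_2$. Then $\mathfrak k=R_2$ is a semisimple Lie algebra, and $Y$ is a Brylinski–Kostant variety for $\mathfrak k$.

**Proof:** The Lie algebra $\mathfrak k$ preserves each $R_w$. So the simply connected group $K$ with this Lie algebra acts on $Y$. The moment map $\mu:Y\to\mathfrak k^*$ is finite. At a general point $d\mu$ is injective, so the Hamiltonian fields of $\mathfrak k$ span the tangent space.

Hence $\mu(Y)$ is the closure of a coadjoint orbit $O$, and this orbit is stable under scalars. The preimage $\tilde O$ of $O$ is a single orbit. The symplectic form on it is the pullback of the Kirillov–Kostant form.

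Suppose that $v\neq0$ lies in an abelian ideal of $\mathfrak k$. Choose $\phi\in O$ with $\phi(v)\ne0$, and put $\phi'=\operatorname{ad}_v^*\phi$. Since $(\operatorname{ad}v)^2=0$, the map
$$\mathbb C^2\to\mu(Y),\qquad (s,u)\mapsto s\phi+u\phi'$$
sends $\{s\neq0\}$ into $O$. On this plane, $v$ is the function $s\phi(v)$, and its Hamiltonian field is $\pm s\,\partial_u$. Thus the Kirillov–Kostant form pulls back to $\pm\phi(v)\,ds\wedge du/s$.

This logarithmic pole persists on every finite cover of $\mathbb C^2$. Some normal finite cover maps to $Y$, with its generic point going to $\tilde O$. In codimension one, that map lifts to a resolution of $Y$ which is an isomorphism over the smooth locus. The symplectic form is regular on the resolution, and we get a contradiction.

So $\mathfrak k$ is semisimple. The orbit $O$ is nilpotent, because it is stable under scalars. The complement of $\tilde O$ in the normal variety $Y$ has codimension at least two. Therefore $R=\mathbb C[\tilde O]$. ■

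**Definition 6.2:** An **orbit family** is a flat morphism $\mathcal Y\to\mathfrak s$ from a cone to a vector space, equivariant for the scalings, together with a fibrewise action of a semisimple group $K$. Each fibre is required to be an affinized orbit cover for $K$, and the fibre over $0$ a Brylinski–Kostant variety.

**Proposition 6.3:** Let $R$ be a graded Poisson algebra with a bracket of degree $-2$, finite over the subalgebra generated by $R_2$. Let $\mathfrak s^*\subset R_2$ be a central subspace. Assume that $\mathcal Y=\operatorname{Spec}R\to\mathfrak s$ is flat, and that its fibre $Y$ over $0$ has symplectic singularities. Then $\mathcal Y\to\mathfrak s$ is an orbit family.

**Proof:** By Proposition 6.1, $Y$ is a Brylinski–Kostant variety for $\mathfrak k=R_2/\mathfrak s^*$. The central extension $R_2\to\mathfrak k$ splits, since $\mathfrak k$ is semisimple. So $K$ acts on $\mathcal Y$ over $\mathfrak s$, and the map $\mathcal Y\to\mathfrak k^*\times\mathfrak s$ is finite.

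By flatness, the ring of each fibre has a filtration with associated graded ring $\mathbb C[Y]$. Hence each fibre is irreducible and normal. The points whose $K$-orbit has dimension $\dim Y$ form an open subset of $\mathcal Y$. Its image in $\mathfrak s$ is open, stable under scaling and contains $0$, so it is all of $\mathfrak s$.

Thus each fibre has a dense orbit, and maps finitely onto the closure of an adjoint orbit. The complement of the dense orbit has codimension at least two. This proves the assertion. ■

## 7. Singularities of character varieties

**Theorem 7.1:** Let $X$ be a smooth connected quasi-projective variety. Let $V$ be an irreducible local system on $X$ whose monodromy around each divisor at infinity has finite order.

(i) At each point over $V$, the normalization of the relative character variety through $V$ is analytically isomorphic to the germ of a Brylinski–Kostant variety at its vertex.

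(ii) At each point over $V$, the normalization of $P_X$ is analytically isomorphic to the germ of an orbit family $\mathcal Y$ at its vertex. On formal germs, the eigenvalue map corresponds to the projection $\mathcal Y\to\mathfrak s$.

(iii) At each point over $V$, the normalization of the character variety $M_X$ is a quotient of such a germ by a finite group.

**Proof:** Let $Z$ be a connected component of the normalization of $P_X$ or of the relative character variety. In both cases it is a component of $Q^\nu$ for a pure natural $Q$. Let $z\in Z$ lie over $V$, and let $x=\nu(z)$.

By Theorem 3.3 (i) and Claim 4.2, the formal branch of $Q$ corresponding to $z$ is the completion of a graded domain generated in degrees 1 and 2. Let $R$ be the normalization of this domain. Then $R$ is graded, and $\hat{\mathcal O}_{Z,z}=\hat R$. The square of an element of degree 1 has degree 2, so $R$ is finite over the subalgebra generated by $R_2$.

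At the generic point of the branch, the bracket of $Z$ is obtained by restricting $\omega$ to the fibres of $f$ and inverting. So it is determined by the bracket of $M$ and the $\tau_{ij}$, and it has degree $-2$. In particular, it preserves $R\subset\hat R$.

Let $\mathfrak s$ be the tangent space of $S=\overline{f(Z)}$. The $\tau_{ij}$ span a central subspace $\mathfrak s^*\subset R_2$. By Theorem 5.2, the map $\operatorname{Spec}R\to\mathfrak s$ is flat at the vertex. Near the vertex, its fibre $Y$ over $0$ is normal, rational and Gorenstein, and the bracket is non-degenerate on the smooth locus of $Y$. All these properties can be read from completions, and by scaling they hold everywhere. Hence $Y$ has symplectic singularities.

Proposition 6.3 shows that $\operatorname{Spec}R$ is an orbit family. For the relative character variety, $\mathfrak s=0$, and $\operatorname{Spec}R$ is a Brylinski–Kostant variety. By Artin approximation, isomorphic completions give isomorphic analytic germs. This proves (i) and (ii).

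The normalization of $M_X=P_X/W$ is the quotient by $W$ of the normalization of $P_X$. This gives (iii). ■

An irreducible representation with finite image satisfies the hypothesis for every compactification. Hence Theorem 7.1 (iii) is a restriction on the abstract group $\pi_1(X)$, at the irreducible points among those studied in [KM].

**Corollary 7.2:** In each dimension, only finitely many analytic germs occur in Theorem 7.1 (i), as $X$, $r$ and $V$ vary. In dimension two, the germ is smooth or an ordinary double point.

**Proof:** In Proposition 6.1, the orbit $O$ projects non-trivially to each simple factor of $\mathfrak k$. A non-zero nilpotent orbit in a simple Lie algebra has dimension at least twice the rank. So $\dim O=2m$ leaves finitely many $\mathfrak k$. Each of these has finitely many nilpotent orbits, and their fundamental groups are finite. For $m=1$ we have $\mathfrak k=\mathfrak{sl}_2$, and the cone is $\mathbb C^2$ or $\mathbb C^2/\pm1$. ■

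The same method shows that the normalized relative variety can be singular only where a Jordan type jumps.

**Theorem 7.3:** Let $V$ be an irreducible quasi-unipotent local system on $X$, with arbitrary Jordan blocks at infinity. Consider a branch at $V$ of the relative character variety. Assume that its general member has the same conjugacy classes of local monodromy as $V$. Then the normalization of this branch is smooth.

**Proof:** The branch lies in the symplectic leaf of $V$. Near $V$, this leaf is the locus in the fibre of $f$ where the Poisson tensor has minimal rank, so its ideal is homogeneous. Its tangent space is $IH^1_V$, so its local ring is generated in degree 1.

Define $R$ as in the proof of Theorem 7.1. By Theorem 5.2, $Y=\operatorname{Spec}R$ has symplectic singularities, with a form $\omega$ of degree 2. The ring $R$ is finite over $\mathbb C[u_1,\dots,u_{2m}]$ for suitable $u_a$ of degree 1.

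Write $du_1\wedge\dots\wedge du_{2m}=g\,\omega^m$. Then $g\in R$ is non-zero and of degree 0, hence a constant. So the finite map $Y\to\mathbb C^{2m}$ is étale in codimension one. By purity of the branch locus it is étale, and $Y$ is smooth. ■

For projective $X$ the assumption of Theorem 7.3 always holds. We then recover the smoothness of the normalization given by [V].

**Caution:** Finiteness of the local monodromy cannot be dropped from Theorem 7.1. Take an irreducible hypergeometric local system of rank 3 on $\mathbb P^1\setminus\{0,1,\infty\}$, with a transvection at $1$ and regular monodromies of finite order at $0$ and $\infty$. The germ of its relative character variety is the transverse slice to the subregular orbit in the nilpotent cone of $\mathfrak{sl}_3$. This is the surface singularity $A_2$, which Corollary 7.2 excludes.

**Remark 7.4:** Singular germs do occur in Theorem 7.1 (i). On a once-punctured curve of genus at least two, an irreducible local system with trivial monodromy at the puncture gives a product of a smooth germ and the nilpotent cone of $\mathfrak{sl}_r$. We do not determine which Brylinski–Kostant varieties are realized by some $X$. Reducible local systems are not treated here.
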